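\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\NN}{\mathscr N}
\newcommand{\Adm}{\mathscr A}
\newcommand{\MM}{\mathscr M}
\newcommand{\tenth}{\tfrac1{10}}

\title{\bfseries Shrinking target problems for the Mandelbrot set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f_c(z)=z^2+c$ and let $M$ be the Mandelbrot set. For $\tau>0$ we consider
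\[
 W_\tau=\bigl\{c\in\C:0<|f_c^n(0)|<e^{-\tau n}\text{ for infinitely many }n\bigr\}.
\]
We prove that, in every open set $U$, the Hausdorff dimension of $W_\tau$ is the supremum of $h_\mu/(\chi_\mu+\tau)$ over all $c\in U\cap\partial M$ and all $f_c$-invariant measures with Lyapunov exponent $\chi_\mu>\tau$. This holds for every $\tau<\log2$ and for all but countably many other $\tau$. No condition is imposed on the critical orbit. For small $\tau$ the result is the Hill--Velani formula, maximized over the parameter. On the real axis the dimension is $\log2/(\log2+\tau)$ for $\tau<\log2$, and the set is empty for $\tau\ge\log2$. The same estimates give the integral means spectrum of the Riemann map of $\C\setminus M$ at every real exponent. At positive exponents it is the upper envelope of the spectra of the Julia sets $J(f_c)$, $c\in\partial M$.
\end{abstract}

\noindent{\small\textit{2020 Mathematics Subject Classification:} 37F35, 37F46, 37C45, 30C55.\\
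\textit{Keywords:} Shrinking targets, Mandelbrot set, Hausdorff dimension, pressure, integral means.}

\section{Introduction}

Let $T$ be a map of a metric space $X$ to itself and let $y\in X$. The shrinking target problem asks how many orbits approach $y$ at a prescribed speed. For exponential speed, the object of study is the set of $x$ such that
\[
 d(T^nx,y)<e^{-\tau n}\quad\text{for infinitely many }n.
\]
This is a dynamical counterpart of the set of very well approximable numbers. As in the Jarn\'ik--Besicovitch theorem, it is usually null, and one asks for its Hausdorff dimension.

Hill and Velani \cite{HV95,HV97} found the answer for expanding rational maps: the dimension is the root $s_\tau$ of the equation $P(s)=\tau s$, where $P(s)$ is the pressure of $-s\log|DT|$. Ji \cite{Ji} recently allowed critical points in the Julia set. Under growth conditions on the derivatives along the critical orbits, the formula persists at every \emph{safe} target, that is, every target which the critical orbits do not approach exponentially fast. Ji also showed that it can fail at unsafe targets. See \cite{HHL} for a survey of other systems.

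The problem has a second form, in which the initial point is fixed and the map varies. Dimension formulas of this kind were proved for $\beta$-transformations by Persson and Schmeling \cite{PS} and by Li, Persson, Wang and Wu \cite{LPWW}. Aspenberg and Persson \cite{AP} obtained upper and lower bounds for families of piecewise expanding interval maps. They assume uniform expansion, and also that derivatives with respect to the point and to the parameter are comparable.

The basic non-expanding case is the return of the critical point to itself in the quadratic family. Exponentially close returns are the ones forbidden by the basic assumption of Benedicks and Carleson \cite{BC}, and they are what makes the critical point an unsafe target. The Lebesgue typical behaviour is known in the real family. Avila and Moreira \cite{AM} proved Sinai's conjecture that almost every non-hyperbolic parameter has polynomial recurrence with exponent one, and Bylund \cite{By} treated the borderline rate $1/n$.

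Here we solve the corresponding dimension problem, in the complex and in the real quadratic family. Lower bounds for the size of parameter sets can be transferred from hyperbolic subsets of Julia sets, as in the work of Tan \cite{Tan} and Shishikura \cite{Sh}. Upper bounds are harder, since they must account for every parameter in $\partial M$, including infinitely renormalizable ones and those with neutral cycles. We prove that the pressure of the individual Julia sets governs the parameter plane in both directions.

\subsection{Statement of results}

Let $f_c(z)=z^2+c$, with filled Julia set $K_c$ and Julia set $J_c$. Let $\MM(c)$ be the set of $f_c$-invariant probability measures on $J_c$, ergodic or not. For $\mu\in\MM(c)$ we write $h_\mu$ for the entropy and $\chi_\mu=\int\log|Df_c|\,d\mu$ for the Lyapunov exponent. The \emph{pressure} is
\[
 P_c(t)=\sup_{\mu\in\MM(c)}(h_\mu-t\chi_\mu),\qquad t\in\R .
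\]
For $t\ge0$ it equals the hyperbolic pressure used in \cite{Ji}; see \cite{PRS}. The root of $P_c(s)=\tau s$ is $s_\tau(c)=\sup_{\mu\in\MM(c)}h_\mu/(\chi_\mu+\tau)$.

For $\tau>0$ and an open set $U\subset\C$, put
\begin{gather*}
 W_\tau=\{c\in\C:0<|f_c^n(0)|<e^{-\tau n}\text{ for infinitely many }n\},
 \qquad W_{\tau+}=\bigcup_{\tau'>\tau}W_{\tau'},\\
 D_U(\tau)=\sup\Bigl\{\frac{h_\mu}{\chi_\mu+\tau}:\ c\in U\cap\partial M,\ \mu\in\MM(c),\ \chi_\mu>\tau\Bigr\}.
\end{gather*}
The inequality $0<|f_c^n(0)|$ only removes the countably many parameters with a periodic critical point. We agree that $\sup\varnothing=\dim_H\varnothing=0$.

\begin{theorem}\label{thm:main}
Let $U\subset\C$ be open. For every $\tau>0$ we have $W_\tau\subset\partial M$ and
\[
 \dim_H(W_{\tau+}\cap U)=D_U(\tau).
\]
For every $\tau<\log2$, and for all but countably many $\tau\ge\log2$, also
\[
 \dim_H(W_{\tau}\cap U)=D_U(\tau).
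\]
If $U$ meets $\partial M$ and $\tau$ is small enough, then $D_U(\tau)=\sup_{c\in U\cap\partial M}s_\tau(c)$.
\end{theorem}

At a possible exceptional value of $\tau$ we only obtain $D_U(\tau)\le\dim_H(W_\tau\cap U)\le D_U(\tau-)$. The restriction $\chi_\mu>\tau$ does not occur in the formula of Hill and Velani. It appears because a return which is too close, compared with the expansion along the critical orbit, creates an attracting cycle. On the real axis the answer is explicit for every $\tau$, and the restriction makes the dimension jump from $1/2$ to $0$.

\begin{theorem}\label{thm:real}
For $0<\tau<\log 2$,
\[
 \dim_H(W_\tau\cap\R)=\frac{\log2}{\log2+\tau}.
\]
For $\tau\ge\log2$ the set $W_\tau\cap\R$ is empty.
\end{theorem}

Moving the target from the critical point to the basin of infinity gives a theorem on the conformal geometry of $M$. Let $\Psi:\{|w|>1\}\to\C\setminus M$ be the Riemann map of Douady and Hubbard \cite{DH1}. Its \emph{integral means spectrum} is
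\[
 \beta_M(t)=\limsup_{r\downarrow1}\frac{\log\int_0^{2\pi}|\Psi'(re^{i\theta})|^t\,d\theta}{|\log(r-1)|}.
\]

\begin{theorem}\label{thm:spectrum}
For every $t\in\R$,
\[
 \beta_M(t)=t-1+\frac1{\log2}\sup_{c\in\partial M}P_c(t).
\]
\end{theorem}

For $c\in M$ and $t>0$, the Riemann map of $\C\setminus K_c$ has spectrum $\beta_c(t)=t-1+P_c(t)/\log2$; see \cite{BMS,PRS}. So for $t>0$ the theorem says that $\beta_M(t)=\sup_{c\in\partial M}\beta_c(t)$. For example, the growth exponent of the lengths of the equipotentials of $M$ is the supremum of the growth exponents for these Julia sets.

\subsection{Outline of the proof}

Put $Q_n(c)=f_c^n(0)$ and $A_n(c)=Df_c^{n-1}(c)$. Sizes in the parameter plane are measured by $Q_n'$, whereas pressure controls $A_n$.

The \emph{upper bounds} have two ingredients. The first is that, at the times which matter, $Q_n'$ and $A_n$ agree up to a factor $e^{o(n)}$. If $Q_n'/A_n$ were exponentially small, there would be an almost invariant quadratic differential with poles on the critical orbit. We make the critical orbit escape by a small quasiconformal perturbation. We then show that the differential has too little mass to have the required residue at the critical value.

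The second ingredient is a count of critical orbits for all parameters near a given $c_*$. The potential $\log|Df|$ is unbounded, so the orbits cannot simply be compared with those of $f_{c_*}$. However, after a close return the critical orbit repeats its own beginning. Such a stretch produces almost no new parameter discs and loses almost no derivative. The remaining stretches are counted by $P_{c_*}$.

For the \emph{lower bounds} we build a Cantor set of parameters. The critical orbit alternates long stays in a horseshoe with single hits of the target, as the orbits in \cite{HV97,Ji} do. After a hit we return to the horseshoe along inverse branches supplied by the past of the critical orbit. This is where $\chi_\mu>\tau$ is used.

Section~\ref{sec:trans} compares the derivatives, Section~\ref{sec:cover} contains the counting argument, and Section~\ref{sec:cantor} constructs the Cantor sets. The theorems are proved in Section~\ref{sec:proofs}.

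\section{Phase and parameter derivatives}\label{sec:trans}

We use the Euclidean metric, and $\lambda B$ is the disc concentric with $B$ and $\lambda$ times as large. When $c$ is fixed we write $f=f_c$ and $c_j=Q_j(c)$, so that $c_0=0$ and $c_1=c$. Let $\NN$ be the compact set of parameters $|c|\le3$ for which $f_c$ has no attracting cycle in $\C$. For $c\in\NN$ we have $c_j\ne0$ for $j\ge1$, and
\[
 A_n=\prod_{j=1}^{n-1}2c_j,\qquad Q_n'(c)=A_nL_n,\qquad\text{where }L_n=\sum_{k=1}^n\frac1{A_k}.
\]
Moreover $|f(z)|>2|z|$ for $|z|>3$. By the Schwarz lemma, no iterate of $f$ maps a disc into a smaller concentric disc.

\begin{definition}
Let $n\ge2$. A parameter $c\in\NN$ is \emph{$n$-admissible} if $|c_j|\le100$ for $j\le n$, and either $|c_n|\le|c_j|/n$ for all $0<j<n$, or $|c_n|\ge2|c_j|$ for all $0<j<n$. The set of these parameters is denoted by $\Adm_n$.
\end{definition}

In both cases
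\begin{equation}\label{eq:adm}
 |c_n-c_j|\ge|c_j|/2\qquad(0<j<n).
\end{equation}
This section is devoted to the following estimate.

\begin{proposition}\label{prop:trans}
Let $\kappa,\epsilon>0$. If $n$ is large enough, then every $c\in\Adm_n$ with $|A_n(c)|\ge e^{\kappa n}$ satisfies $|Q_n'(c)|\ge e^{-\epsilon n}|A_n(c)|$.
\end{proposition}

Non-vanishing of $L_n$, or of its limit, is known for postcritically finite parameters \cite{DH2,Ts} and under a summability condition \cite{Le}; see also \cite{GS}. We need a bound which is uniform in the parameter. We use the transfer operator of Levin, Sodin and Yuditskii \cite{LSY}, as do \cite{Ts,Le}.

\subsection{Preparations}

\begin{fact}\label{fact}
Let $c\in\NN$ and let $\mu$ be an ergodic invariant probability measure on $K_c$. Then $\chi_\mu\ge0$, $h_\mu\le\log 2$ and $h_\mu\le2\chi_\mu$. If $c$ is real and $\mu$ is carried by $\R$, then $h_\mu\le\chi_\mu$. If $\mu(J_c)=0$, then $h_\mu=\chi_\mu=0$. Entropy is upper semicontinuous on the space of invariant probability measures on $K_c$.
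\end{fact}

Indeed, a measure with $\mu(J_c)=0$ is carried by a cycle of Siegel discs. The other assertions are due to Przytycki \cite{P93}, Ruelle \cite{Ru} and Lyubich \cite{Ly}.

The next two lemmas are uniform versions of estimates of Przytycki \cite{P93} and of Levin, Przytycki and Shen \cite{LPS}. The proofs follow their methods.

\begin{lemma}\label{lem:return}
Let $c\in\NN$, $0<r\le1/3$ and $m\ge1$. If $|x|\le r$ and $|f^m(x)|\le r$, then $m\ge\frac13\log(1/r)$. In particular, at most $3n/\log(1/r)$ of the points $c_1,\dots,c_n$ lie in $\overline{B(0,r)}$.
\end{lemma}

\begin{proof}
We have $|f^j(x)|\le3$ for $j\le m$, and $|f(z)-f(x)|\le5r^2$ for $|z|<2r$. If $5r^28^{m-1}\le r/2$, then induction gives $|f^m(z)-f^m(x)|\le r/2$ for these $z$. Then $f^m$ maps $B(0,2r)$ into a smaller concentric disc, which is impossible. Hence $8^m>4/(5r)$, which implies the claim.
\end{proof}

\begin{lemma}\label{lem:lps}
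There is an absolute constant $C_1$ such that the following hold for $c\in\NN$.
\begin{enumerate}
\item[(1)] Let $0<r\le1/6$, $m\ge1$, and let $x_j=f^j(x)$ satisfy $|x_0|\le r$, $|x_m|\le r$ and $|x_j|\ge r$ for $0<j<m$. Then $2r|Df^{m-1}(x_1)|\ge\exp(-C_1m/\log(1/r))$.
\item[(2)] If $0\le i<j$, $|c_j|\le1/6$ and $|c_i|\le|c_k|$ for $i<k\le j$, then
\[
 |A_{j+1}|\ge|A_{i+1}|\exp\bigl(-C_1(j-i)/\log(1/|c_j|)\bigr).
\]
\item[(3)] For each $\epsilon>0$ there is $C_\epsilon$, independent of $c$, with $|A_k|\ge C_\epsilon^{-1}e^{-\epsilon k}$ for all $k\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $1\le j\le m$, let $\rho_j\le r$ be the largest radius such that the inverse branch $g_j$ of $f^{m-j}$ with $g_j(x_m)=x_j$ is defined on $B(x_m,\rho_j)$. Thus $\rho_1\le\dots\le\rho_m=r$. The image of $g_j$ does not contain $B(c,9r^2)$, since otherwise an iterate maps $B(0,3r)$ into $B(0,2r)$. By the Koebe quarter theorem,
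\begin{equation}\label{eq:quarter}
 \rho_j|g_j'(x_m)|\le4(9r^2+|x_{j-1}|^2).
\end{equation}
Suppose $\theta=\rho_j/\rho_{j+1}<1$. Then $g_{j+1}(w)=c$ for some $w$ with $|w-x_m|=\rho_j$, and $w=c_{m-j}$ has modulus at most $2r$. By Lemma~\ref{lem:return} this happens for $\nu\le3m/\log(1/2r)$ values of $j$. For each of them, the Koebe growth theorem and \eqref{eq:quarter} give
\[
 |x_j|^2=|g_{j+1}(w)-g_{j+1}(x_m)|\le40|x_j|^2\,\theta/(1-\theta)^2,
\]
so $\theta>1/50$. Hence $\rho_1\ge50^{-\nu}r$, and \eqref{eq:quarter} with $j=1$ yields $2r|Df^{m-1}(x_1)|\ge50^{-\nu-1}$. Since $1\le3m/\log(1/r)$, this proves (1).

(2) Put $i_0=i$, and let $i_{l+1}$ minimize $|c_k|$ over $i_l<k\le j$, until $j$ is reached. Apply (1) with $x=c_{i_l}$, $m=i_{l+1}-i_l$ and $r=|c_{i_{l+1}}|\le|c_j|$, and multiply.

(3) Choose $r\le1/6$ with $C_1/\log(1/r)\le\epsilon$. Part (2) with $i=0$ controls the orbit up to its last visit to $\overline{B(0,r)}$. It remains to bound $|Df^m|$ from below by a constant times $e^{-\epsilon m}$ along orbit segments in $\{r\le|z|\le3\}$. If this failed, there would be arbitrarily long such segments, for parameters in $\NN$, with $|Df^m|<e^{-\epsilon m}$. A limit of their empirical measures would be an invariant measure with negative exponent for some parameter in $\NN$. This contradicts Fact~\ref{fact}.
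\end{proof}

The following lemma is where admissibility enters the proof of Proposition~\ref{prop:trans}.

\begin{lemma}\label{lem:cluster}
Let $\sigma>0$. Then
\[
 \inf\{|A_{j+1}(c)|:\ c\in\Adm_n,\ 0<j<n,\ |c_j|\le e^{-\sigma n}\}\longrightarrow\infty\qquad(n\to\infty).
\]
\end{lemma}

\begin{proof}
Suppose that $A_{j+1}$ stays bounded along a sequence of such triples $(n,c,j)$ with $n\to\infty$. We pass to subsequences freely. Let $p$ minimize $|c_k|$ over $0<k\le j$. By Lemma~\ref{lem:lps}(2), $A_{p+1}$ is bounded. Let $p'$ minimize $|c_k|$ over $0<k<p$. If $|c_p/c_{p'}|$ is bounded below, then Lemma~\ref{lem:lps}(1) with $x=c_{p'}$ and $r=|c_{p'}|$ shows that $A_{p'+1}$ is bounded too, and we replace $p$ by $p'$. There are at most $6/\sigma$ visits to $B(0,e^{-\sigma n/2})$ before time $n$, so the replacements stop. We may therefore assume that
\[
 \sigma n/6\le p<n,\qquad A_pc_p=O(1),\qquad |c_p|=o(\Delta),\quad\text{where }\Delta=\min_{0<i<p}|c_i|.
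\]

For $0<i<p$, the inverse branch $g_i$ of $f^{p-i}$ with $g_i(c_p)=c_i$ is univalent on $B(0,\Delta)$ and omits $0$. The image of $g_1$ contains $B(c,\Delta/8|A_p|)$, whose radius is much larger than $|c_p|^2$. So Koebe's theorems give, for $z=O(|c_p|)$,
\begin{gather*}
 f^p(z)=c_p+(1+o(1))A_pz^2=O(|c_p|),\qquad Df^{p-1}(f(z))=(1+o(1))A_p,\\
 f^i(z)=g_i(f^p(z))=(1+o(1))c_i\quad\text{uniformly in }0<i<p .
\end{gather*}
Write $n=lp+i$ with $0\le i<p$. As $l$ is bounded, $c_{kp}=O(|c_p|)$ for $k\le l$. If $i>0$, then $c_n=(1+o(1))c_i$, contrary to \eqref{eq:adm}. Hence $n=lp$ and $c_n=o(\Delta)$, so admissibility forces $|c_n|\le|c_p|/n$. Consequently
\[
 A_{n+1}=(1+o(1))\prod_{k=1}^l2A_pc_{kp}\longrightarrow0 .
\]
But $|A_{n+1}|\ge e^{-2C_1/\sigma}$ by Lemma~\ref{lem:lps}(2) with $i=0$, a contradiction.
\end{proof}

\subsection{A perturbation with escaping critical orbit}

Write $|dw|^2$ for area, and put
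\[
 \omega=\sum_{k=1}^n|w-c_k|^{-7/4}\,|dw|^2 .
\]
Each summand is a doubling measure on $\C$ with the same absolute constant, hence so is $\omega$. Also $\omega(B(0,20))=O(n)$.

\begin{lemma}\label{lem:surgery}
There is an absolute constant $C_2$, and for each $\kappa>0$ there is $\kappa'\in(0,\kappa/8)$, with the following property. Let $0<\sigma\le1/4$, let $n$ be large in terms of $\kappa$ and $\sigma$, and let $c\in\NN$ satisfy $|A_n|\ge e^{\kappa n}$. Then there are $r\le e^{-\kappa n/4}$, a continuous map $\tilde f:\C\to\C$ equal to $f$ outside $B(0,r)$, and a set $X$ of at most $2n$ points, such that the measure
\[
 \nu=\sum_{j=0}^N\tilde f^j_*\omega,\qquad N=\lfloor e^{\kappa'n}\rfloor,
\]
satisfies $\nu(B(z,e^{-3\sigma n}/4))\le e^{C_2\sqrt\sigma\,n}$ whenever $|z|\le4$ and $\dist(z,X)\ge e^{-3\sigma n}$.
\end{lemma}

\begin{proof}
{\it Step 1. The map.} By Cauchy's estimate, $|f^{n-1}|>3$ somewhere in $B(c,4/|A_n|)$. So there is $x$ with $|x|\le2e^{-\kappa n/2}$ and $|f^n(x)|>3$. Put $K=\lceil2+12/\kappa\rceil$, $\kappa'=\kappa/(12K)$ and $\Lambda=e^{\kappa'n}$. By Lemma~\ref{lem:return}, the orbit of $x$ visits $\overline{B(0,e^{-\kappa n/4})}$ fewer than $K$ times. It therefore misses an annulus $\{r/\Lambda<|z|\le r\}$ with $r=\Lambda^{-i}e^{-\kappa n/4}$ and $0\le i<K$. Note that $|x|\le e^{-\kappa n/3}\le r/\Lambda$. Replacing $x$ by the last point of its orbit in $\overline{B(0,r)}$, we have
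\[
 |x|\le r/\Lambda,\qquad |f^j(x)|>r\ \ (j\ge1),\qquad |f^n(x)|>3 .
\]
Let $\tilde f=\vartheta\circ f$, where
\[
 \vartheta(w)=w+x^2\max\{0,1-|w-c|/r^2\}.
\]
The map $\vartheta-\mathrm{id}$ is $\Lambda^{-2}$-Lipschitz. So $\vartheta$ is a homeomorphism with dilatation $1+O(\Lambda^{-2})$, and $\tilde f^j$ is $2$-quasiregular for $j\le N$. The critical orbit of $\tilde f$ is $\tilde f^j(0)=f^j(x)$, $j\ge1$. Let $X$ be its part in $B(0,20)$, and put $d(z)=\min\{1,\dist(z,X)\}$.

{\it Step 2. A Harnack inequality.} Let $|z|\le8$, $d=d(z)$ and $j\le N$. The $2^j$ inverse branches $g$ of $\tilde f^j$ on $B(z,d)$ are $2$-quasiconformal embeddings. They are therefore uniformly quasisymmetric on $B(z,d/2)$; see \cite[Theorem 11.14]{He}. Thus for each $g$ there is $\rho>0$ with
\[
 B(g(z),\rho)\subset g(B(z,d/4))\subset g(B(z,d/2))\subset B(g(z),C\rho).
\]
Here and below $C$ denotes absolute constants. As $\omega$ is doubling, summation over $g$ and $j$ gives $\nu(B(z,d/2))\le C\nu(B(z,d/4))$. Hence $u(z)=\nu(B(z,d(z)/4))$ satisfies $u(z')\le Cu(z)$ when $|z'-z|\le d(z)/5$.

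If $|z'|=7$, then an orbit of $\tilde f$ visits $B(z',1/4)$ at most once, and it must start in $B(0,20)$ to do so. So $u(z')\le Cn$. For a segment $\gamma$ joining $z\in B(0,7)$ to the circle $|z'|=7$, we get
\begin{equation}\label{eq:harnack}
 u(z)\le Cn\exp\Bigl(C\int_\gamma\frac{|dw|}{d(w)}\Bigr).
\end{equation}

{\it Step 3. Choice of the segment.} This step is a form of Przytycki's chain lemma \cite[Lemma 3.1]{P99}. Let $|z|\le4$ and $d(z)\ge e^{-3\sigma n}$. The part of $\gamma$ within $e^{-3\sigma n}/2$ of $z$ contributes at most $1$ to the integral. The average of the remaining part over all directions is at most
\[
 11+\frac1{2\pi}\int_{e^{-3\sigma n}/2<|w-z|<11}\frac{|dw|^2}{|w-z|\dist(w,X)} .
\]
The region where $\dist(w,X)\ge\sqrt\sigma|w-z|$ contributes at most $C\sigma n/\sqrt\sigma$. For $y\in X$, the inequality $|w-y|<\sqrt\sigma|w-z|$ implies $\frac23|y-z|\le|w-z|\le2|y-z|$. So the integral of $|w-z|^{-1}|w-y|^{-1}$ over the region where it holds is at most $C\sqrt\sigma$. The average is thus at most $C\sqrt\sigma\,n$, and \eqref{eq:harnack} finishes the proof.
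\end{proof}

\subsection{Proof of Proposition~\ref{prop:trans}}

Let $\sigma>0$ be small, and take $\kappa',r,\tilde f,X,N,\nu$ from Lemma~\ref{lem:surgery}. Put $a_k=1/A_k$ and $S=\sum_{k\le n}|a_k|$. By Lemma~\ref{lem:lps}(3), $S=e^{o(n)}$ uniformly in $c$. Define
\[
 R(z)=\sum_{k=1}^{n-1}\frac{a_k}{z-c_k},\qquad \mathcal TR(w)=\sum_{f(z)=w}\frac{R(z)}{f'(z)^2}.
\]
The operator $\mathcal T$ sends $\frac1{z-c_k}$ to $\frac1{2c_k}\bigl(\frac1{w-c_{k+1}}-\frac1{w-c}\bigr)$. Since $a_{k+1}=a_k/2c_k$,
\begin{equation}\label{eq:ruelle}
 R(w)=\mathcal TR(w)+\frac{L_n}{w-c}-\frac{a_n}{w-c_n}.
\end{equation}

Let $\lambda=|R|\,|dz|^2$. All inequalities between measures below are on $B(0,20)$, which contains its preimage under $\tilde f$. There we have $\lambda\le CS\omega$. The density of $f_*\lambda$ is at least $|\mathcal TR|$, so \eqref{eq:ruelle} gives
\[
 \lambda\le\tilde f_*\lambda+f_*(\lambda|_{B(0,r)})+C(|L_n|+|a_n|)\,\omega .
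\]
To bound the middle term, let $|z|<r$, $w=f(z)$, $u=|w-c|$ and $v=|w-c_{k+1}|$. Then $|z|^2=u<r^2$ and $|c_k|^2\le u+v$. The push-forward of $|z-c_k|^{-1}|dz|^2$ has density
\[
 \frac{|z-c_k|+|z+c_k|}{4uv}\le\frac{4\sqrt u+2\sqrt v}{4uv}\le2\min\{u,v\}^{-3/2}\le2r^{1/2}\min\{u,v\}^{-7/4}
\]
at $w$. Hence $\lambda\le\tilde f_*\lambda+\theta\omega$ with $\theta=C(|L_n|+|a_n|+r^{1/2}S)$. By iteration, $\lambda\le CS\tilde f^j_*\omega+\theta\nu$ for $1\le j\le N$. Averaging over $j$, we get for large $n$
\begin{equation}\label{eq:mass}
 \lambda\le(\theta+CS/N)\,\nu\le C\bigl(|L_n|+e^{-\kappa'n/2}\bigr)\nu .
\end{equation}

Choose $0<\rho<e^{-2\sigma n}$ such that the circle $|z-c|=\rho$ is at distance at least $e^{-3\sigma n}$ from $X\cup\{c_1,\dots,c_n\}$. This is possible because that set has at most $3n$ points. The sum of the residues of $R$ inside the circle is $1+\sum a_{j+1}$, taken over the $0<j<n-1$ with $|c_j|^2<\rho$. There are at most $3/\sigma$ such $j$. By Lemma~\ref{lem:cluster}, the sum has modulus at least $1/2$ for large $n$. So $|R(z)|\ge1/2$ at some point $z$ of the circle. The mean value inequality on $B(z,e^{-3\sigma n}/4)$, together with \eqref{eq:mass} and Lemma~\ref{lem:surgery}, gives
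\[
 1\le Ce^{(6\sigma+C_2\sqrt\sigma)n}\bigl(|L_n|+e^{-\kappa'n/2}\bigr).
\]
Since $\kappa'$ does not depend on $\sigma$, we may assume $6\sigma+C_2\sqrt\sigma<\min\{\epsilon,\kappa'/2\}$. Then $|L_n|\ge e^{-\epsilon n}$ for large $n$. \qed

\section{Pressure and covers of the parameter plane}\label{sec:cover}

Write $P_c^+(t)=\max\{0,P_c(t)\}$.

\begin{proposition}\label{prop:cover}
Let $c_*\in\partial M$, $t\in\R$ and $\epsilon>0$. There is a neighborhood $U_*$ of $c_*$ such that, for all large $n$, the set $\Adm_n\cap U_*$ is a finite union of nonempty sets $E$ with the following properties. Each $E$ lies in a disc $B_E$ with $\diam Q_j(2B_E)\le1/2$ for $1\le j\le n$, and
\[
 \sum_E\ \sup_{c\in E}|A_n(c)|^{-t}\le e^{n(P^+_{c_*}(t)+\epsilon)}.
\]
If $c_*$ is real, the same holds for $\Adm_n\cap U_*\cap\R$, with the pressure computed only from measures carried by $\R$.
\end{proposition}

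The proof combines Yomdin's subdivision method \cite{Yo} with the bound periods of \cite{BC}. The principle that orbit segments without expansion contribute no entropy also underlies \cite{BCS,DT}.

\subsection{Sublevel sets}

\begin{lemma}\label{lem:yomdin}
Let $B$ be a disc, $p\ge1$, and let $g_1,\dots,g_m$ be holomorphic and bounded by $e^p$ on $2B$. Then $Y=\{z\in B:\max_i|g_i(z)|\le1\}$ is covered by at most $Cmp^4$ discs $B'$ with $2B'\subset2B$ and $\diam g_i(2B')\le1/2$ for all $i$. The constant $C$ is absolute.
\end{lemma}

\begin{proof}
Assume that $B$ is the unit disc. For some $1\le k\le Cp$, the Taylor polynomials $T_i$ of degree $k$ satisfy $|g_i-T_i|\le1$ on $\frac32B$. Let $Z$ be the set of zeros of those $T_i$ which do not vanish identically, and put
\[
 \rho(z)=\min\bigl\{\tfrac12,\max\{\dist(z,Z)/k,\ e^{-p}\}\bigr\}.
\]
If $z\in Y$, then $|g_i|\le7$ on $B(z,\rho(z))$. Indeed, if $\rho(z)\le\dist(z,Z)/k$, then $|T_i|\le(1+1/k)^k|T_i(z)|\le2e$ there. Otherwise $\rho(z)\le e^{-p}$, and we use $|g_i'|\le2e^p$ on $\frac32B$.

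By the Schwarz lemma, the discs $B'=B(z,\rho(z)/200)$, $z\in Y$, have the required properties. By Vitali's lemma, $Y$ is covered by a family of them for which the discs $\frac15B'$ are disjoint. As $\rho$ is $1$-Lipschitz and $\#Z\le mk$, their number is at most $C\int_{2B}\rho^{-2}|dz|^2\le Cmk^3p$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:cover}}

Write $P^+=P_{c_*}^+(t)$ and fix a small $\alpha>0$. The constants in $O(\alpha n)$ depend only on $t$.

{\it Step 1. Subdivision of discs.} Fix a large integer $m$ and put $\eta=300^{-m}\alpha$. Call a disc $B$ \emph{$k$-small} if $\diam Q_j(2B)\le\eta$ for $1\le j\le k$. Suppose that such a disc contains $c\in\Adm_n$. The recursion $Q_{j+1}=Q_j^2+Q_1$ shows that $|Q_{k+i}-c_{k+i}|\le300^i\eta$ on $2B$ for $i\le\min\{m,n-k\}$. This has two consequences.
\begin{itemize}
\item[(a)] If $k<n$, then $B$ is covered by a bounded number of $(k+1)$-small discs. The bound is absolute, by Cauchy's estimate.
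\item[(b)] If $k+m\le n$ and $w_1,\dots,w_m\in\C$, then the parameters $c\in B\cap\Adm_n$ with $|c_{k+i}-w_i|\le2\eta$ for all $i\le m$ are covered by at most $e^{\alpha m}$ discs which are $(k+m)$-small.
\end{itemize}
For (b), apply Lemma~\ref{lem:yomdin} to $g_i=(Q_{k+i}-w_i)/2\eta$ with $p=6m$. It gives $Cm^5$ discs, and we choose $m$ so that $Cm^5\le e^{\alpha m}$.

{\it Step 2. Truncated potentials.} Let $\varphi_\delta(z)=\log(2\max\{|z|,\delta\})$. For small $\delta$, the topological pressure of $-t\varphi_\delta$ for $f_{c_*}$ on $K_{c_*}$ is at most $P^++\alpha$. For $t\ge0$ this follows from the variational principle, Fact~\ref{fact} and $\varphi_\delta\ge\log|Df|$. For $t<0$, the upper semicontinuous functions $\mu\mapsto h_\mu-t\int\varphi_\delta\,d\mu$ decrease to $h_\mu-t\chi_\mu$ on a compact space, so their maxima converge to the maximum of the limit.

For such a $\delta$ there are thus a multiple $\ell$ of $m$ and a finite $(\ell,\eta\delta/2)$-spanning set $\mathcal S\subset K_{c_*}$ with
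\begin{equation}\label{eq:span}
 \sum_{x\in\mathcal S}e^{-t\Sigma(x)}\le e^{\ell(P^++2\alpha)},\qquad \Sigma(x)=\sum_{k=0}^{\ell-1}\varphi_\delta(f_{c_*}^k(x)).
\end{equation}
Let $I=\lceil7/\alpha\rceil$. We choose $\delta_1>\dots>\delta_{I+1}$ successively, with the corresponding $\ell_i$ and $\mathcal S_i$. Each $\delta_{i+1}$ is very small in terms of $\alpha,m,\delta_i$ and $\ell_i$.

By compactness, there are $n_1$ and a $1$-small disc $U_*$ centered at $c_*$ with the following property. If $c\in\Adm_n\cap U_*$, $j\le n-n_1$ and $i\le I$, then some $x\in\mathcal S_i$ satisfies
\begin{equation}\label{eq:shadow}
 |c_{j+k}-f_{c_*}^k(x)|\le\eta\delta_i\qquad(0\le k<\ell_i).
\end{equation}
The values of $\varphi_{\delta_i}$ at these two points differ by at most $\eta\le\alpha$.

{\it Step 3. Bound periods.} Assume $t>0$, and let $c\in\Adm_n\cap U_*$. The sums $\sum_{0<j<n}\varphi_{\delta_i}(c_j)$ decrease with $i$, and they lie between $\log|A_n|\ge-n$ and $6n$. So there is $i\le I$ such that, with $\delta=\delta_i$ and $\delta'=\delta_{i+1}$,
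\begin{equation}\label{eq:pigeon}
 \sum_{0<j<n}(\varphi_\delta-\varphi_{\delta'})(c_j)\le\alpha n .
\end{equation}

Let $j\in(0,n)$ be the first index with $|c_j|<\delta'$, if there is one. Put $\eta'=\eta/100$, and let $b\ge0$ be maximal such that
\[
 |c_{j+k}-c_k|\le\eta'|c_k|\qquad(1\le k\le b).
\]
By \eqref{eq:adm}, $j+b<n$. We call $\{j,\dots,j+b\}$ a \emph{bound period}, and we repeat the construction from the index $j+b+1$ on. By Lemma~\ref{lem:return}, each bound period starts after time $m$, and there are at most $3n/\log(1/\delta')$ of them.

The identity $c_{j+b+1}-c_{b+1}=c_j^2\prod_{k=1}^b(c_{j+k}+c_k)$ and the maximality of $b$ give $\eta'|c_{b+1}|\le|c_j|^2(1+\eta')^b|A_{b+1}|$. Therefore
\[
 \prod_{k=0}^b|2c_{j+k}|^2\ge4|c_j|^2(1-\eta')^{2b}|A_{b+1}|^2\ge2\eta'(1-\eta')^{3b}|A_{b+2}| .
\]
By Lemma~\ref{lem:lps}(3), the sum of $\log|2c_k|$ over the bound period is at least $-\alpha b-C(\alpha,m)$. As $\delta'$ is small, the sum over all bound periods is at least $-2\alpha n$. Outside the bound periods $\log|2c_k|=\varphi_{\delta'}(c_k)$. So \eqref{eq:pigeon} gives
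\begin{equation}\label{eq:outside}
 \log|A_n|\ge\sum_{\substack{0<k<n\\ k\text{ in no bound period}}}\varphi_\delta(c_k)-3\alpha n .
\end{equation}
If $t\le0$, we take $i=1$ and declare that there are no bound periods. In place of \eqref{eq:outside} we then use $\log|A_n|\le\sum_{0<k<n}\varphi_{\delta_1}(c_k)$.

{\it Step 4. Coding.} Cut $\{2,\dots,n\}$ into consecutive blocks of length $\ell=\ell_i$, the last one possibly shorter. A full block ending before $n-n_1$ is \emph{free} if it meets no bound period. It is \emph{bound} if it lies in a bound period and omits the first index of that period. All other blocks are \emph{exceptional}. The number of exceptional blocks is at most $6n/\log(1/\delta_{i+1})$ plus a constant. By the choice of $\delta_{i+1}$, their total length is at most $\alpha n/(6+\log(1/\delta_i))$ for large $n$.

The \emph{code} of $c$ consists of $i$, the list of bound periods, and, for each free block, a point $x\in\mathcal S_i$ which shadows it as in \eqref{eq:shadow}. Since the bound periods are so few, there are at most $e^{\alpha n}$ possibilities for the first two items. For either sign of $t$, Step 3 gives
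\begin{equation}\label{eq:weight}
 |A_n(c)|^{-t}\le e^{O(\alpha n)}\prod_{\text{free blocks}}e^{-t\Sigma(x)} .
\end{equation}

{\it Step 5. Counting.} We claim that the parameters with a given code are covered by $e^{O(\alpha n)}$ discs which are $n$-small. Start from $U_*$ and go through the blocks, discarding the discs which contain no such parameter. In exceptional blocks use (a). In free blocks use (b), taking for $w_1,\dots,w_m$ the corresponding points of the orbit of $x$.

Consider finally $m$ consecutive indices $k+1,\dots,k+m$ of a bound block, whose bound period starts at $j$. Let $B$ be a $k$-small disc with center $\hat c$. For $1\le l\le m$ we have $1\le k+l-j\le k$, because $j\ge m$. So every $c\in B$ with the given code satisfies
\[
 |c_{k+l}-Q_{k+l-j}(\hat c)|\le|c_{k+l}-c_{k+l-j}|+\eta\le2\eta ,
\]
and (b) applies again. This proves the claim.

Let the sets $E$ be the nonempty intersections of these discs with the corresponding code classes. Summing \eqref{eq:weight} over the codes, and using \eqref{eq:span} and $P^+\ge0$, we obtain the bound $e^{nP^++O(\alpha n)}$. It remains to take $\alpha$ small.

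In the real case, replace $K_{c_*}$ by $K_{c_*}\cap\R$ throughout. \qed

\section{Cantor sets of parameters}\label{sec:cantor}

In this section we prove the lower bounds.

\begin{proposition}\label{prop:lower}
Let $U$ be open, $c_*\in U\cap\partial M$, $\mu\in\MM(c_*)$ and $0<\tau<\chi_\mu$. Then $\dim_H(W_\tau\cap U)\ge h_\mu/(\chi_\mu+\tau)$. Moreover, $\dim_H(W_\tau\cap\R)\ge\log2/(\log2+\tau)$ for $0<\tau<\log2$.
\end{proposition}

\subsection{Inverse branches}

\begin{lemma}\label{lem:horseshoe}
Let $c_*\in U\cap\partial M$, and let $\mu\in\MM(c_*)$ have entropy $h$ and exponent $\chi$. Assume that almost every ergodic component of $\mu$ has positive exponent, and let $0<\eta<\chi$. Then there are a disc $U_0\subset U$ meeting $\partial M$, a disc $V$, distinct inverse branches $F_{1,c},\dots,F_{N,c}:V\to\tenth V$ of an iterate $f_c^q$, and an inverse branch $G_c:B(0,r_0)\to\tenth V$ of an iterate $f_c^{q_0}$, all holomorphic in $c\in U_0$, such that
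\[
 N\ge e^{q(h-\eta)},\qquad 2e^{-q(\chi+\eta)}\le|F_{i,c}'|\le\tfrac12e^{-q(\chi-\eta)} .
\]
\end{lemma}

\begin{proof}
Inverse branches defined near a closed disc persist under small changes of $c$. So it suffices to find them, with a smaller $\eta$, for one parameter in $U\cap\partial M$.

Let $\mu$ be ergodic. By Katok's theory \cite[Theorem 11.6.1]{PU}, $f_{c_*}$ has a transitive expanding repeller with entropy greater than $h-\eta/2$, all of whose invariant measures have exponent within $\eta/2$ of $\chi$. Let $V$ be a small disc centered at a periodic point of the repeller, and let $q$ be a large multiple of its period. Take the inverse branches of $f_{c_*}^q$ on $2V$ which send this point to a point of the repeller in $\frac1{20}V$. They have the required number and derivatives.

In general, approximate $(h,\chi)$ by a finite convex combination $\sum_a\lambda_a(h_a,\chi_a)$ of the values at ergodic components. Construct a system as above, on a disc $V_a$, for each of them. These systems persist at a nearby parameter in $\partial M$ with infinite critical orbit. For that parameter, the backward orbit of the fixed point of a branch on $V_a$ is dense in the Julia set and avoids $0$. Composing a high power of this branch with a local inverse, we obtain an inverse branch which maps a neighborhood of $\overline{V_a}$ into $\tenth V_{a+1}$, the indices being cyclic. Now join, by these fixed branches, arbitrary words in the successive systems whose times are close to $\lambda_aq$. For large $q$ this gives the required system on $V=V_1$.

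Finally, $0$ is not periodic and its backward orbit accumulates on the whole Julia set. This provides $G_c$.
\end{proof}

Call an inverse branch $\psi$ of $Q_n$ \emph{regular} if $Q_1,\dots,Q_{n-1}$ have no zero on its image. The next lemma lets us compose it with dynamical inverse branches.

\begin{lemma}\label{lem:star}
Let $\psi$ be a regular inverse branch of $Q_n$ on a disc $B$ with center $b$. Let $H_c:B'\to\tenth B$ be an inverse branch of $f_c^m$ on a disc $B'$, holomorphic in $c\in\psi(B)$. Then there is a regular inverse branch $\psi*H:B'\to\psi(\tenth B)$ of $Q_{n+m}$ such that $c=(\psi*H)(z)$ satisfies
\[
 c_n=H_c(z),\qquad \frac12\le\frac{|(\psi*H)'(z)|}{|\psi'(b)|\,|H_c'(z)|}\le2 .
\]
\end{lemma}

\begin{proof}
For $z\in B'$, the map $u\mapsto H_{\psi(u)}(z)$ sends $B$ into $\tenth B$. It has a unique fixed point $u(z)$, whose multiplier $\lambda$ satisfies $|\lambda|\le1/9$ by Cauchy's estimate. Thus $u$ is holomorphic and $u'=H_c'(z)/(1-\lambda)$. Put $\psi*H=\psi\circ u$. The derivative bound follows from Koebe's theorem for $\psi$. Regularity holds because $Df_c^m(c_n)\ne0$.
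\end{proof}

Fix the objects of Lemma~\ref{lem:horseshoe}. There is a regular inverse branch $\psi_0:V\to U_0$ of some $Q_T$. To see this, let $p(c)$ be the fixed point of $F_{1,c}$. The family $(Q_n)$ is not normal on $U_0$, so by Montel's theorem it cannot omit both $p(c)$ and $-p(c)$. Hence $Q_n-p$ vanishes at some point of $U_0$, for some $n$. This is a Misiurewicz parameter, and the zero is simple by \cite[Chapter V]{DH2}. For large $k$ and $z\in V$, Rouch\'e's theorem shows that the equation $Q_n(c)=F_{1,c}^k(z)$ has exactly one nearby solution $c$. This solution is $\psi_0(z)$.

For a regular inverse branch $\psi:V\to U_0$, write $\|\psi\|$ for the value of $|\psi'|$ at the center of $V$. For a word $w=w_1\dots w_k$ put $\psi_w=(\cdots(\psi*F_{w_1})\cdots)*F_{w_k}$. By Lemma~\ref{lem:star},
\begin{equation}\label{eq:size}
 e^{-qk(\chi+\eta)}\le\|\psi_w\|/\|\psi\|\le e^{-qk(\chi-\eta)} .
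\end{equation}
Distinct words of the same length give distinct inverse branches of the same polynomial, so their images are disjoint.

\subsection{Hitting the target}

\begin{lemma}\label{lem:hit}
Let $0<\tau_1<\chi-\eta$, and let $\psi:V\to U_0$ be a regular inverse branch of $Q_T$. There is $C$ such that the following holds for all large $k$ and all words $w$ of length $k$. Put $r=e^{-\tau_1qk}$ and $n=T+qk+q_0$. Then there is a regular inverse branch $\tilde\psi_w:V\to\psi_w(\tenth V)$ of some $Q_{n'}$, $n'>n$, with
\[
 |Q_n|\le Cr\ \text{ on }\tilde\psi_w(V),\qquad \|\tilde\psi_w\|\ge C^{-1}r\|\psi_w\| .
\]
\end{lemma}

\begin{proof}
Implied constants may depend on $\psi$, but not on $k$ or $w$. Let $\xi=\psi_w*G$, an inverse branch of $Q_n$ on $B(0,r_0)$, and let $\Omega=\xi(B(0,kr))$. An \emph{island of scale $\rho$} is an inverse branch $H_c:V\to B(0,r_0/2)$ of an iterate of $f_c$, holomorphic in $c\in\Omega$, such that $|H_c|\asymp\rho$ and $|H_c'|\asymp\rho$ on $V$. It suffices to find an island $H$ of scale $r$. Indeed, its image then lies in $B(0,kr/10)$, and we can take $\tilde\psi_w=(\xi|_{B(0,kr)})*H$.

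{\it Step 1. Branches along the critical orbit.} For $c$ in the image of $\xi$, we have $c_{T+q(i-1)}=F_{w_i,c}(c_{T+qi})$ for $1\le i\le k$, and $c_{T+qk}=G_c(c_n)$. By regularity and compactness, the inverse branch $\Gamma^0_c$ of $f_c^{T-1}$ sending $c_T$ to $c$ is defined on a disc of fixed radius about $c_T$. So there is a constant $i_0$ such that, for $i_0\le i\le k$,
\[
 \Gamma_{i,c}=\Gamma_c^0\circ F_{w_1,c}\circ\dots\circ F_{w_i,c}
\]
is univalent on $V$ and sends $c_{T+qi}$ to $c$.

Let $\gamma_i(c)$ be the value of $|\Gamma_{i,c}'|$ at the center of $V$. The function $\log\gamma_i\circ\xi$ is harmonic and $O(k)$ on $B(0,r_0)$, so it varies by $O(k^2r)$ on $B(0,kr)$. Thus $\gamma_i(c)\asymp\gamma_i:=\gamma_i(\xi(0))$ on $\Omega$. Put $a=\gamma_k$. Then $\log(1/a)=O(k)$. Since $\tau_1<\chi-\eta$, we also have $r/a\ge e^{\kappa k}$ for some constant $\kappa>0$.

{\it Step 2. Scales between $\sqrt a$ and $1$.} Let $i_0\le i<k$ and take a letter $e\ne w_{i+1}$. The set $F_{w_{i+1},c}(V)$ contains a disc of definite radius about $c_{T+qi}$, and it is disjoint from $F_{e,c}(V)$. By Koebe's theorem, the function $\Gamma_{i,c}\circ F_{e,c}-c$ and its derivative both have modulus $\asymp\gamma_i$ on $V$. As $\Omega\times V$ is simply connected,
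\begin{equation}\label{eq:root1}
 \sqrt{\Gamma_{i,c}\circ F_{e,c}-c}
\end{equation}
is well defined. It is an island of scale $\sqrt{\gamma_i}$, provided $i_0$ is large enough. Since $\gamma_{i_0}\asymp1$ and $\gamma_{i+1}\asymp\gamma_i$, there are islands of every scale in $[\sqrt a,1]$.

{\it Step 3. Smaller scales.} The map $\Gamma_c=\Gamma_{k,c}\circ G_c$ is univalent on $B(0,r_0)$, sends $c_n$ to $c$, and has $|\Gamma_c'(0)|\asymp a$. Let $H$ be an island of scale $\rho\ge re^{\kappa k}$. Then $|c_n|<kr=o(\rho)$ on $\Omega$, so by Koebe's theorem
\begin{equation}\label{eq:root2}
 \sqrt{\Gamma_c\circ H_c-c}
\end{equation}
is an island of scale $\sqrt{a\rho}$.

Put $\rho_l=a(r/a)^{2^l}$. Then $\rho_0=r$, $\rho_l=\sqrt{a\rho_{l+1}}$, and $\rho_l\ge re^{\kappa k}$ for $l\ge1$. Let $l$ be the first index with $\rho_l\ge\sqrt a$. It is bounded independently of $k$, and $\rho_l\le1$. Step 2 gives an island of scale $\rho_l$, and $l$ applications of \eqref{eq:root2} give one of scale $r$.
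\end{proof}

\subsection{Proof of Proposition~\ref{prop:lower}}

Ergodic components with zero exponent have zero entropy. Discarding them and normalizing multiplies $h=h_\mu$ and $\chi=\chi_\mu$ by the same factor, which is at least $1$. So we may assume that Lemma~\ref{lem:horseshoe} applies, and also that $h>0$. Choose $\eta<h$ and $\tau_1$ with $\tau<\tau_1<\chi-\eta$, and let
\[
 0<s<\frac{h-\eta}{\chi+\eta+\tau_1}.
\]

{\it Construction.} We build a tree of regular branches in stages, starting from $\psi_0$. At the beginning of a stage there are finitely many terminal branches $\psi$. We choose a large $k$ and attach to each $\psi$ the tree of all $\psi_w$ with $|w|\le k$. To each $\psi_w$ with $|w|=k$ we then attach the single child $\tilde\psi_w$ of Lemma~\ref{lem:hit}.

The compact sets $\psi(\overline{\tenth V})$, which we call cylinders, are nested along the tree. Their diameters tend to zero, so they define a Cantor set $\mathcal C\subset U$. By regularity, $c_j\ne0$ for all $c\in\mathcal C$ and $j\ge1$. At each stage we take $k$ so large that $Ce^{-\tau_1qk}<e^{-\tau n}$ in Lemma~\ref{lem:hit}, for all terminal branches. Then $\mathcal C\subset W_\tau$.

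{\it Dimension estimate.} Let $\nu$ be the probability measure on $\mathcal C$ which splits mass equally among children, and write $\nu(\psi)$ for the mass of the cylinder of $\psi$. By \eqref{eq:size}, the ratio $\nu(\psi)/\|\psi\|^s$ decreases from $\psi$ to $\psi*F_i$. Over a whole stage it is multiplied by at most
\[
 C^s\exp\bigl(-qk[h-\eta-s(\chi+\eta+\tau_1)]\bigr),
\]
which is less than $1$ if $k$ is large. So the ratio is bounded on the whole tree.

Let $Y\subset\mathcal C$ have at least two points, and let $\psi$ be the last branch whose cylinder contains $Y$. Then $Y$ meets the cylinders of two children $\psi*F_i$ and $\psi*F_j$. These children have disjoint images. Koebe's theorem and \eqref{eq:size} give $\diam Y\ge C'^{-1}\|\psi\|$, with $C'$ depending only on $V,q,\chi,\eta$. Hence $\nu(Y)=O((\diam Y)^s)$, and $\dim_H\mathcal C\ge s$ by the mass distribution principle. Letting $\eta\to0$ and $\tau_1\to\tau$ proves the first assertion.

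{\it The real case.} Take $c_*=-2$ and $V=B(1,1/4)$. Since $f_{-2}(2\cos\theta)=2\cos2\theta$, all inverse branches of $f_{-2}^q$ on $2V$ are real and have derivative $\asymp2^{-q}$ on $V$. A definite proportion of them map $\overline V$ into $\tenth V$. So Lemma~\ref{lem:horseshoe} holds with $h=\chi=\log2$, with $U_0$ centered at $-2$, and with branches $F_{i,c}$, $G_c$ which are real for real arguments. We reserve the leftmost and rightmost branches $F_{i,c}$ and form words from the others. For large $q$ this does not affect the bound on $N$.

We have $Q_n(-2)=2>p(-2)$ for $n\ge2$. For $c$ slightly larger than $-2$, the orbit $c_2,c_3,\dots$ decreases until it is below $p(c)$. So some $Q_n-p$ has a real zero in $U_0$, and $\psi_0$ can be taken real. The operation $*$ preserves reality, by uniqueness of the fixed point.

In \eqref{eq:root1}, one of the two reserved letters $e$ makes the radicand positive for real arguments. In \eqref{eq:root2}, one of the two islands $\pm H$ does so. All branches of the tree are then real, and $\mathcal C\subset\R$. \qed

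\section{Proofs of Theorems~\ref{thm:main}, \ref{thm:real} and~\ref{thm:spectrum}}\label{sec:proofs}

\subsection{The dimension formula}

\begin{lemma}\label{lem:times}
Let $\tau'>0$ and $c\in W_{\tau'+}$. Then for infinitely many $n$,
\begin{equation}\label{eq:good}
 c\in\Adm_n,\qquad |c_n|\le e^{-\tau'n},\qquad |A_n(c)|\ge e^{\tau'n}.
\end{equation}
\end{lemma}

\begin{proof}
The critical point is recurrent and not periodic, so $c\in M\cap\NN$. There are $\tau''>\tau'$ and arbitrarily large $N$ with $|c_N|<e^{-\tau''N}$. Start with $n=N$. As long as there is $0<j<n$ with $|c_j|<N|c_n|$, replace $n$ by $j$. By Lemma~\ref{lem:return} with $r=e^{-\tau'N}$, for large $N$ this stops after at most $3/\tau'$ steps. At the final $n$ we have $c\in\Adm_n$, $|c_n|\le N^{3/\tau'}e^{-\tau''N}$ and $n\ge\tau'N/3$. Finally, $2|c_n||A_n|\ge e^{-C_1/\tau'}$ by Lemma~\ref{lem:lps}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
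If $c\in W_\tau$, then $Q_n'(c)$ is unbounded, by Lemma~\ref{lem:times} and Proposition~\ref{prop:trans}. Since $|Q_n|\le2$ on $M$, the point $c\in M$ is not an interior point. Thus $W_\tau\subset\partial M$.

{\it The lower bound.} Proposition~\ref{prop:lower}, applied with rates decreasing to $\tau$, gives $\dim_H(W_{\tau+}\cap U)\ge D_U(\tau)$.

{\it The upper bound.} Fix $s>D_U(\tau)$, $\tau'>\tau$ and $c_*\in U\cap\partial M$. By countable stability of dimension, it suffices to show that $\dim_H(W_{\tau'+}\cap U_*)\le s$ for some neighborhood $U_*$ of $c_*$.

Let $\mathcal K\subset\R^2$ be the closure of $\{(\beta\chi_\mu,\beta h_\mu):0\le\beta\le1,\ \mu\in\MM(c_*)\}$. It is compact and convex, and its points $(x,y)$ with $x>\tau$ satisfy $y\le D_U(\tau)(x+\tau)$. So no point of $\mathcal K$ satisfies both $y-s(x+\tau')\ge0$ and $x-\tau'\ge0$. By separation of convex sets, there are $a,b\ge0$ with
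\[
 a\bigl(y-s(x+\tau')\bigr)+b(x-\tau')<0\quad\text{on }\mathcal K .
\]
By compactness we may take $a>0$. With $t=s-b/a\le s$, this says that
\begin{equation}\label{eq:dual}
 P_{c_*}^+(t)<(2s-t)\tau' .
\end{equation}

Apply Proposition~\ref{prop:cover} with this $t$ and a small $\epsilon$. Let $Y_n$ be the set of $c\in U_*$ which satisfy \eqref{eq:good}, so that $W_{\tau'+}\cap U_*\subset\limsup Y_n$. If $E$ meets $Y_n$, then $|Q_n|\le2$ on $2B_E$. By Lemma~\ref{lem:yomdin} for the function $e^{\tau'n}Q_n$, the set $E\cap Y_n$ is covered by $O(n^4)$ discs $B'$ with $\diam Q_n(2B')\le e^{-\tau'n}$. Suppose that $B'$ has radius $\rho$ and contains $c\in E\cap Y_n$. Cauchy's estimate and Proposition~\ref{prop:trans} give $\rho\le e^{(\epsilon-\tau')n}|A_n(c)|^{-1}$. Since $|A_n(c)|\ge e^{\tau'n}$ and $t\le s$,
\[
 \rho^s\le e^{n(s\epsilon-(2s-t)\tau')}|A_n(c)|^{-t}.
\]
So $Y_n$ has a cover with
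\[
 \sum\rho^s\le O(n^4)\exp\Bigl(n\bigl[P^+_{c_*}(t)-(2s-t)\tau'+(1+s)\epsilon\bigr]\Bigr).
\]
By \eqref{eq:dual} this is summable in $n$ when $\epsilon$ is small. Hence $\mathcal H^s(\limsup Y_n)=0$, which proves the first formula.

{\it The set $W_\tau$.} We have $W_{\tau+}\subset W_\tau\subset W_{\sigma+}$ for $\sigma<\tau$. So the second formula holds wherever the nonincreasing function $D_U$ is continuous from the left, in particular outside a countable set. Now let $\sigma<\tau<\log2$ and $\lambda=(\tau-\sigma)/(\log2-\sigma)$. For $c\in M$, the measure of maximal entropy $\mu_c$ has exponent $\log2$. If $\chi_\mu>\sigma$, then $(1-\lambda)\mu+\lambda\mu_c$ has exponent greater than $\tau$. Its entropy and exponent differ from those of $\mu$ by $O(\lambda)$. Hence $D_U(\sigma)\to D_U(\tau)$ as $\sigma\uparrow\tau$.

{\it Small $\tau$.} By Shishikura's theorem \cite{Sh}, some $c\in U\cap\partial M$ has hyperbolic dimension greater than $1$. It therefore has a measure with $h_\mu>\chi_\mu$, and $s_\tau(c)>1$ for small $\tau$. On the other hand, $\chi_\mu\le\tau$ implies $h_\mu/(\chi_\mu+\tau)\le1$, by Fact~\ref{fact}. So for small $\tau$ the condition $\chi_\mu>\tau$ does not change the supremum.
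\end{proof}

\subsection{The real quadratic family}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
The lower bound is contained in Proposition~\ref{prop:lower}. For the upper bound, repeat the preceding argument with the real version of Proposition~\ref{prop:cover}. Only measures carried by $\R$ now occur. They satisfy $h_\mu\le\min\{\chi_\mu,\log2\}$, so $h_\mu/(\chi_\mu+\sigma)\le\log2/(\log2+\sigma)$. Thus $\dim_H(W_{\sigma+}\cap\R)\le\log2/(\log2+\sigma)$ for every $\sigma>0$, and we let $\sigma\uparrow\tau$.

Now let $c\in W_\tau\cap\R$. Then $c=-a$ with $0<a<2$, and $0<|c_j|<a$ for $j\ge2$. With $v(x)=\sqrt{a^2-x^2}$, we have for $0<|x|<a$
\[
 \frac{|f'(x)|\,v(x)}{v(f(x))}=2\sqrt{\frac{a^2-x^2}{2a-x^2}}\le\sqrt{2a}.
\]
Hence $|A_n|=O((2a)^{n/2})$. Lemma~\ref{lem:times} applies with every $\tau'<\tau$ and gives $\tau\le\frac12\log(2a)<\log2$.
\end{proof}

\subsection{The integral means spectrum}

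\begin{proof}[Proof of Theorem~\ref{thm:spectrum}]
Let $\Phi=\Psi^{-1}$, and let $\phi_c$ be the B\"ottcher coordinate of $f_c$. For $|c|\le3$ it is defined on $|z|>3$, and $y(c)=\phi_c^{-1}(50)$ lies in $B(50,1)$. By \cite{DH1}, $\Phi(c)^{2^{n-1}}=\phi_c(c_n)$ when $|c_n|>3$. Put
\[
 X_n=\{c\notin M:\Phi(c)^{2^{n-1}}=50\},\qquad Z_n(t)=\sum_{c\in X_n}|Q_n'(c)|^{-t}.
\]
The sets $X_n$ approach $\partial M$. For large $n$ and $c\in X_n$ we have $c_n=y(c)$ and $|c_j|\le8$ for $j<n$, so $X_n\subset\Adm_n$.

On $X_n$, Koebe's theorem gives $2^n|\Phi'(c)|\asymp1/\dist(c,M)$, which tends to infinity. Differentiating $\Phi(c)^{2^{n-1}}=\phi_c(c_n)$ therefore shows that $|Q_n'|\asymp2^n|\Phi'|$ on $X_n$. By Koebe's theorem again,
\[
 \int_0^{2\pi}|\Psi'(re^{i\theta})|^t\,d\theta\asymp2^{n(t-1)}Z_n(t)\qquad(2^{-n}\le r-1\le2^{1-n}).
\]
So we must show that $\limsup\frac1n\log Z_n(t)$ equals $P(t):=\sup_{c\in\partial M}P_c(t)$.

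As $c\to1/4$ along the main cardioid, the exponent of the repelling fixed point tends to $0$. Hence $P(t)\ge0$. For the same reason, and by Fact~\ref{fact}, $P(t)$ is the supremum of $h_\mu-t\chi_\mu$ over $c\in\partial M$ and ergodic $\mu\in\MM(c)$ with $\chi_\mu>0$.

{\it The upper bound.} Let $\epsilon>0$, let $n$ be large and let $c\in X_n$. Lemma~\ref{lem:lps}(3) gives $|Q_n'|\le e^{\epsilon n}|A_n|$. We also have $|Q_n'|\ge e^{-\epsilon n}|A_n|$. This is Proposition~\ref{prop:trans} if $|A_n|\ge e^{\epsilon n}$, and otherwise it follows from $|Q_n'|\ge1$.

Cover $\partial M$ by finitely many neighborhoods $U_*$ from Proposition~\ref{prop:cover}. If a disc $B_E$ meets $X_n$, then it is disjoint from $M$ and $\Phi^{2^{n-1}}$ has positive real part on it. As $B_E$ is connected and $\Phi$ is injective, $B_E$ contains only one point of $X_n$. Hence
\[
 \limsup_{n\to\infty}\frac1n\log Z_n(t)\le P(t)+(1+|t|)\epsilon .
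\]

{\it The lower bound.} Let $c_*\in\partial M$, and let $\mu\in\MM(c_*)$ be ergodic with $\chi_\mu>0$. Apply Lemma~\ref{lem:horseshoe}. For a parameter in $U_0\cap\partial M$, all inverse branches of all iterates are defined on $B(50,4)$. The images of $B(50,3)$ shrink to points and accumulate on the whole Julia set. So, after shrinking $U_0$ about this parameter, there is an inverse branch $H_c:B(50,2)\to\tenth V$ of some $f_c^{q_1}$, holomorphic in $c\in U_0$.

Choose a regular inverse branch $\psi:V\to U_0$ of some $Q_T$, as in Section~\ref{sec:cantor}. For $|w|=k$, the map $\xi=\psi_w*H$ is an inverse branch of $Q_n$, where $n=T+qk+q_1$. The map $y\circ\xi$ sends $B(50,2)$ into $B(50,1)$, so it has a fixed point $u$. Then $\xi(u)\in X_n$ and $|Q_n'(\xi(u))|^{-1}\asymp\|\psi_w\|$. These $N^k$ points are distinct, and \eqref{eq:size} gives
\[
 \limsup_{n\to\infty}\frac1n\log Z_n(t)\ge h_\mu-t\chi_\mu-(1+|t|)\eta .
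\]
Since $\epsilon$, $\eta$, $c_*$ and $\mu$ are arbitrary, the theorem follows.
\end{proof}

\end{document}
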